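\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\title{Local solvability for real-analytic CR structures of finite ideal type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rem}[Def]{Remark}
\theoremstyle{plain}
\newtheorem{Pro}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Teo}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\VV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We determine the degrees in which the Poincar\'e lemma holds for the tangential Cauchy--Riemann complex of a real-analytic CR manifold of finite ideal type. It holds in degree $q$, for hyperfunctions or for Gevrey functions of order close to one, if and only if no Levi form is nondegenerate with exactly $q$ negative eigenvalues. The codimension is arbitrary, and no convexity or constancy of rank or signature is assumed. The result is microlocal and extends to involutive structures. The proof combines a microlocal decomposition that commutes with the complex with the Heisenberg commutation relations, which prevent cohomology from concentrating where the Levi form degenerates.
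\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Our purpose is to solve overdetermined systems of real-analytic complex vector fields near points where the Levi form degenerates. Hoepfner and Ragognette \cite{HR} used FBI transforms and a microlocal decomposition to describe the wave-front sets of a hyperfunction, and deduced regularity for analytic equations away from the characteristic set. The theory behind their work \cite{CT1,Tr,BCH} is that of involutive structures. Its central question is decided on the characteristic set: when is every closed form of a given degree locally exact?

Let $\Sigma_q$ be the set of characteristic covectors at which the Levi form is nondegenerate and has exactly $q$ negative eigenvalues. Each point of $\Sigma_q$ obstructs solvability in degree $q$, as in Lewy's example. This is due to Sato, Kawai and Kashiwara \cite{SKK} for microfunctions, to Andreotti, Fredricks and Nacinovich \cite{AFN} for smooth forms, and to Malaspina and Nicola \cite{MN} for Gevrey forms. We prove the converse. \emph{On a real-analytic CR manifold of finite ideal type, of any codimension, the Poincar\'e lemma holds in degree $q$ for hyperfunctions if and only if $\Sigma_q=\emptyset$. The same is true in the Gevrey classes of order close to one} (Theorem~\ref{local}). In microlocal terms, the cohomology sheaves $\mathcal H^q$ of the complex with microfunction coefficients satisfy
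\begin{equation}\label{support}
\operatorname{supp}\mathcal H^q=\overline{\Sigma_q}\qquad\text{for every }q.
\end{equation}
Finite ideal type is Kohn's condition \cite{Kohn}, in its geometric form and without pseudoconvexity. For hypersurfaces it excludes only a set of germs of infinite codimension, and the theorem is false without it; see Section~\ref{final}.

The proof rests on two ideas. The first is a microlocal decomposition that \emph{commutes with the complex}. It allows us to turn a homotopy formula with a very weak gain into one with an exponential gain. The second removes the degenerate points. A Weyl algebra acts on the complex. A stratum of degenerate points is so thin that some element $Q$ of this algebra has a symbol that almost vanishes on it. If the complex is exact off the stratum, then a high power of $Q$ is homotopic to a very small operator. Taking commutators, we find that the identity is also homotopic to a very small operator. The commutator computation is the one in Wielandt's proof \cite{Wi} that the Heisenberg relation has no bounded solutions. Its use here is modelled on Bernstein's inequality and on the involutivity of characteristics.

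Let us describe what was known about sufficiency. The classical vanishing theorems \cite{AH,SKK} require, at every characteristic covector, at least $q+1$ negative or at least $n-q+1$ positive eigenvalues, where $n$ is the number of vector fields. Kashiwara and Schapira \cite{KS} allow a degenerate Levi form if the number of its negative eigenvalues is constant. For a single equation of principal type, Tr\'epreau \cite{Trep} proved that condition $(\Psi)$ characterizes solvability in microfunctions. For structures of corank one, Treves' homological condition gives a complete answer, by Cordaro and Treves \cite{CT2} for hyperfunctions and by Cordaro and Hounie \cite{CH} for smooth forms. A CR structure with $n\ge1$ has corank at least $n$, and these results do not reach it in general.

On one side of a hypersurface, $\bar\partial$-cohomology without growth conditions vanishes above the largest number of negative Levi eigenvalues, by Andreotti--Grauert theory and \cite{EV}. This accounts for part of \eqref{support}, but it covers neither the lower degrees nor the Gevrey classes. The $L^2$ methods for degenerate Levi forms, such as \cite{KZ,HaRa}, assume inequalities between sums of eigenvalues, whereas our hypothesis concerns only their signs at generic points. Necessary conditions at degenerate points are given in \cite{HN}, and Gevrey solvability is deduced from smooth solvability in \cite{CC}. We do not settle the smooth category.

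The paper has two parts. In the first, Section~\ref{prelim} sets up the geometry and Section~\ref{results} states the theorems and reduces them to one microlocal assertion. The second part proves that assertion. Section~\ref{calculus} transfers the complex to phase space, Section~\ref{decomp} constructs the microlocal decomposition, Section~\ref{homotopy} produces the homotopy formulas, and Section~\ref{proofmain} returns to hyperfunctions. Two estimates of a classical nature are proved in the Appendix.

We write $B_r(\alpha)$ for an open ball and $\one_E$ for the characteristic function of $E$. The open $r$-neighborhood of $E$ is $E_r$, and $E_{-r}=\{\alpha:B_r(\alpha)\subset E\}$. Positive constants $C,c$ may change from line to line.

\section{Preliminaries}\label{prelim}

Let $\Omega$ be a real-analytic manifold of dimension $N=n+m$, with $n,m\geq1$, and let $\VV\subset\C T\Omega$ be a real-analytic involutive subbundle of rank $n$. It is a CR structure if $\VV\cap\overline{\VV}=0$. Locally there are real-analytic functions $Z_1,\dots,Z_m,t_1,\dots,t_n$ with linearly independent differentials whose dual frame $M_1,\dots,M_m,L_1,\dots,L_n$ is such that the $L_j$ span $\VV$ (see \cite{Tr}). These vector fields commute, and
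\begin{equation}\label{weyl}
L_jZ_k=0,\qquad M_lZ_k=\delta_{kl}.
\end{equation}
A $q$-form is a sum $f=\sum_{|I|=q}f_I\,\dd t_I$, and $\LL f=\sum_j\dd t_j\wedge L_jf$. In the CR case this is the tangential Cauchy--Riemann complex. Since $(Z,t)$ are coordinates on the complexification of $\Omega$, the complex is locally exact in positive degrees on real-analytic forms.

On $T^*\Omega\setminus0$ put
\[
\ell_j(x,\xi)=\xi(L_j),\qquad \kappa(x,\xi)=\big(Z(x),\xi(M_1),\dots,\xi(M_m)\big)\in\C^{2m}.
\]
The characteristic set is $\Sigma=\{\ell_1=\dots=\ell_n=0\}$. The Levi form at a point of $\Sigma$ is the Hermitian matrix $\frac1i\{\ell_j,\bar\ell_k\}$, where $\{\xi_1,x_1\}=1$. We denote by $\Sigma_{\deg}$ the set where it is singular.

\begin{Def}[Finite Ideal Type]
Let $\Gamma\subset T^*\Omega\setminus0$ be open and conic. We say that $\VV$ is \emph{of finite ideal type} in $\Gamma$ if there is no nonempty real-analytic submanifold $S\subset\Sigma\cap\Gamma$ such that every $\C T_\alpha S$ contains a nonzero linear combination of the Hamilton fields $H_{\ell_j}$. We say that $\VV$ is \emph{generically nondegenerate} in $\Gamma$ if $\dim(\Sigma_{\deg}\cap\Gamma)<2m$. We omit $\Gamma$ when $\Gamma=T^*\Omega\setminus0$.
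\end{Def}

\begin{Rem}\label{CRcase}
For a CR structure, $\Sigma$ is a manifold of dimension $2m$, and $\sum c_jH_{\ell_j}$ is tangent to it exactly when $\sum c_jL_j$ is in the kernel of the Levi form. Hence \emph{a CR structure of finite ideal type is generically nondegenerate}. A hypersurface is of finite ideal type exactly when none of its real-analytic submanifolds is everywhere tangent to a nonzero Levi-null $(0,1)$-vector. This is Kohn's condition on holomorphic dimension \cite{Kohn}. For a pseudoconvex hypersurface it is equivalent to the absence of complex curves \cite{DF}.
\end{Rem}

The functions $(t,\ell,\kappa)$ are complex symplectic coordinates, so the $H_{\ell_j}$ span $\ker\dd\ell\cap\ker\dd\kappa$. Thus finite ideal type means that, on every real-analytic submanifold $S\subset\Sigma\cap\Gamma$, the map $\dd\kappa$ is injective on $\C T_\alpha S$ for a dense set of $\alpha$.

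For the rest of this section assume that $\VV$ is of finite ideal type and generically nondegenerate in $\Gamma$. Work in coordinates, and let $U\subset\subset\Gamma$ be open and semialgebraic. The facts we use about subanalytic sets are in \cite{DM}.

\begin{Lem}\label{strat}
There is a finite increasing chain of compact subanalytic sets, starting at $\partial U$ and ending at $\overline U$, with the following property. For consecutive members $X'\subset X$, the set $S=X\setminus X'$ is a real-analytic submanifold of one of three kinds:
\begin{itemize}
\item[(E)] $S=U\setminus\Sigma$;
\item[(N)] $S\subset\Sigma\setminus\Sigma_{\deg}$ and $\dim S=2m$;
\item[(T)] $S\subset\Sigma$ and $\dim S<2m$.
\end{itemize}
In cases {\rm(N)} and {\rm(T)}, $\dd\kappa$ is injective on every $\C T_\alpha S$.
\end{Lem}

\begin{proof}
First remove $U\setminus\Sigma$ from $\overline U$. Suppose we have reached $X$, with $X\cap U\subset\Sigma$ of dimension $d$. Let $S$ be the set of points near which $X\cap U$ is a $d$-dimensional analytic manifold and at which $\dd\kappa$ is injective on its complexified tangent space. Finite ideal type forces $d\le 2m$. If $d=2m$, we also discard $\Sigma_{\deg}$ from $S$. Then $S$ is subanalytic and open in $X$, and $(X\setminus S)\cap U$ has dimension less than $d$.
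\end{proof}

\begin{Lem}\label{loj}
Let $S=X\setminus X'$ be as above and let $\nu\geq2$ be an integer. There is $C$ such that the following holds for small $\delta>0$, for $\alpha_0\in S\setminus X'_\delta$ and with $\Lambda=\delta^{-C}$.
\begin{enumerate}
\item In case {\rm(E)}, $\max_j|\ell_j(\alpha_0)|\geq1/\Lambda$. In case {\rm(N)}, all Levi eigenvalues at $\alpha_0$ have modulus at least $1/\Lambda$.
\item In cases {\rm(N)} and {\rm(T)} there is a holomorphic polynomial $p$ on $\C^{2m}$, of degree at most $2$ and with coefficients bounded by $\Lambda$, such that
\[
\big|p(\kappa(\alpha))-|\alpha-\alpha_0|^2\big|\leq\Lambda|\alpha-\alpha_0|^3,\qquad\forall\alpha\in S.
\]
\item In case {\rm(T)} there is a holomorphic polynomial $Q_0$, of degree at most $\nu$ and with coefficients bounded by $\Lambda$, such that $|Q_0(\kappa(\alpha))|\leq\Lambda|\alpha-\alpha_0|^{\nu+1}$ for all $\alpha\in S$. It is equal to one coordinate of $\C^{2m}$ minus a polynomial in the other coordinates.
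\end{enumerate}
\end{Lem}

\begin{proof}
Parametrize $S$ near $\alpha_0$ by orthonormal coordinates $y$ on its tangent space. The complexification of $y\mapsto\kappa$ is an immersion. Hence some group $w'$ of $\dim S$ coordinates of $\C^{2m}$ is a holomorphic chart on its image. Let $p$ be the sum of the squares of the first order Taylor polynomials of the functions $y_j(w')$. If $\dim S<2m$, any remaining coordinate is a holomorphic function of $w'$ on the image. Subtracting the Taylor polynomial of order $\nu$ of this function from that coordinate gives $Q_0$.

Since $S$ is bounded and embedded, all the assertions hold with some $\Lambda$ that is locally bounded in $\alpha_0\in S$. The set $S\setminus X'_\delta$ is compact, so the infimum of the values of $\Lambda$ that work on it is finite. As a function of $\delta$, this infimum is globally subanalytic. It is therefore bounded by a power of $1/\delta$.
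\end{proof}

\section{Local and microlocal solvability}\label{results}

As in \cite{HR}, $WF_{C^\omega}$ denotes the analytic wave-front set of a hyperfunction. We write $G^s$ for the Gevrey class of order $s$. Forms of degree $-1$ are zero.

\begin{Teo}\label{micro}
Let $\VV$ be of finite ideal type and generically nondegenerate in $\Gamma$. Let $0\leq q\leq n$ and assume that $\Sigma_q\cap\Gamma=\emptyset$. Let $K\subset\Gamma$ be a closed conic subset of $T^*_{x_0}\Omega\setminus0$. If $f$ is a hyperfunction $q$-form near $x_0$ and $WF_{C^\omega}(\LL f)\cap K=\emptyset$, then there is a hyperfunction $(q-1)$-form $u$ near $x_0$ such that
\[
WF_{C^\omega}(f-\LL u)\cap K=\emptyset.
\]
Moreover, there is $s_0>1$, independent of $f$, such that $u$ can be taken in $G^s$ whenever $f\in G^s$ and $1<s<s_0$.
\end{Teo}

The proof is completed in Section~\ref{proofmain}. For the converse we quote two results.

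The first is the structure theorem of \cite[Ch.~III, \S2.3]{SKK}. Near a point of $\Sigma_q$ in the cosphere bundle, $\mathcal H^j=0$ for $j\neq q$, and $\mathcal H^q$ is a sheaf on $\Sigma$ isomorphic to the sheaf of microfunctions of an $m$-dimensional manifold. Together with Theorem~\ref{micro}, this gives \eqref{support} wherever $\VV$ is of finite ideal type and generically nondegenerate.

The second is the theorem of \cite{MN}, which we need only for real-analytic CR structures. If $q\geq1$ and $\Sigma_q$ has a point over $x_0$, then for every $s>1$ some germ at $x_0$ of a closed $G^s$ $q$-form has no $G^s$ primitive.

\begin{Teo}\label{local}
Let $\VV$ be a real-analytic CR structure of finite ideal type and let $1\leq q\leq n$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\Sigma_q=\emptyset$.
\item[(b)] At every point, every germ of a closed hyperfunction $q$-form is exact.
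\item[(c)] At every point there is $s_0>1$ such that, for $1<s<s_0$, every germ of a closed $G^s$ $q$-form has a $G^s$ primitive.
\end{enumerate}
For any generically nondegenerate involutive structure of finite ideal type, {\rm(a)} is equivalent to {\rm(b)} and implies {\rm(c)}.
\end{Teo}

\begin{proof}
Assume (a). By Remark~\ref{CRcase} we may apply Theorem~\ref{micro} with $K=T^*_{x_0}\Omega\setminus0$. If $f$ is closed, then $f-\LL u$ is closed and real-analytic near $x_0$, so it has a real-analytic primitive. This proves (b) and (c).

Suppose now that $\alpha_0\in\Sigma_q$ lies over $x_0$. In the CR case (c) fails by \cite{MN}. By the structure theorem, $\mathcal H^q$ has a nonzero section supported on the ray of $\alpha_0$. Microfunctions form a flabby sheaf and the other $\mathcal H^j$ vanish nearby. Hence this section is represented by a closed microfunction form supported on that ray. Lift it to a hyperfunction form $f$ near $x_0$. Then $\LL f$ is real-analytic, so $\LL f=\LL f'$ with $f'$ real-analytic. The closed form $f-f'$ is not exact at $x_0$, so (b) fails.
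\end{proof}

For a hypersurface, the Levi forms at the two characteristic rays over a point are opposite. This gives the following special case.

\begin{Cor}
Consider a real-analytic hypersurface of finite ideal type in $\C^{n+1}$. If, for one coorientation, its Levi form has at most $k$ negative eigenvalues at every point, then {\rm(b)} and {\rm(c)} hold for $k<q<n-k$. If it has at least $k$ eigenvalues of each sign on a dense set, they hold for $1\le q<k$ and for $n-k<q\le n$.
\end{Cor}

\section{The complex on the FBI side}\label{calculus}

From now until the end of Section~\ref{proofmain} we assume the hypotheses of Theorem~\ref{micro}. Fix coordinate balls $\omega'\subset\subset\omega$ centered at $x_0$, such that $Z$ and the coefficients of $L_j,M_k$ are holomorphic near $\overline\omega$. Put $K^*=K\cap\{0.7\leq|\xi|\leq1.5\}$, and choose an open semialgebraic set $U$ with
\[
K^*\subset U\subset\subset\Gamma\cap\{x\in\omega',\ 0.6<|\xi|<1.7\}.
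\]

\subsection{Differential operators of high order}

For $\beta=(y,\eta)$ and small $h>0$ let
\[
e_\beta(x)=(\pi h)^{-N/4}e^{i\eta\cdot(x-y)/h-(x-y)^2/2h},\qquad T_hf(\beta)=(2\pi h)^{-N/2}\langle f,e_\beta\rangle.
\]
The FBI transform $T_h$ is an isometry from $L^2(\R^N)$ into $L^2(\R^{2N})$. To a differential operator $w$ we associate the operator $[w]$ on $L^2(U)$ with kernel
\[
[w](\alpha,\beta)=(2\pi h)^{-N}\int_\omega(we_\beta)\,\overline{e_\alpha}\,\dd x.
\]
We let these operators act on forms, declaring the $\dd t_I$ orthonormal, and we set
\[
J=[1],\qquad D=[-ih\LL].
\]

A \emph{letter} is an operator $a_0+hb-ih\sum a_j\partial_j$ whose coefficients are holomorphic, and bounded by a fixed constant, on a fixed complex neighborhood of $\overline\omega$. Its symbol is $a_0+\sum a_j\xi_j$. A \emph{word} of length $k$ is a product of $k$ letters. The next lemma is proved in Appendix~\ref{appwords}.

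\begin{Lem}\label{words}
Let $w$ be a word of length $k\leq1/h$.
\begin{enumerate}
\item We have $|[w](\alpha,\beta)|\leq C^{k+1}h^{-N}e^{-c|\alpha-\beta|^2/h}$. If the symbols of all the letters vanish at $\alpha_0\in U$, the right side may be multiplied by $(|\beta-\alpha_0|+\sqrt{kh})^k$.
\item Let $w=w_1w_2$ be a splitting into two words. If $\alpha$ or $\beta$ lies in $U_{-r}$, the kernels of $[w_1][w_2]-[w]$ and of $[w]^*-[w^*]$ at $(\alpha,\beta)$ are bounded by $C^kh^{-C}e^{-cr^2/h}$.
\end{enumerate}
\end{Lem}

We call $Z_k$, $-ihM_k$ and $-ihL_j$ the \emph{generators}. For a polynomial $p$ on $\C^{2m}$ we write $\hat p=p(Z,-ihM)$, with the factors in a fixed order. By \eqref{weyl}, $\hat p$ commutes with $\LL$. Its symbol is $p\circ\kappa$.

\begin{Lem}\label{funct}
Let $w$ be a polynomial of degree at most $\nu$ in the generators, with coefficients bounded by $\Lambda$ and with symbol $\sigma$. Let $\phi$ be a polynomial of degree $k$ in one variable. If $\alpha\in U$ and $\sqrt{\nu kh}\leq\varrho\leq c$, then
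\[
\big\|[\phi(w)]\one_{B_\varrho(\alpha)}\big\|\leq C\sup\{|\phi(z)|:|z-\sigma(\alpha)|\leq C_\nu\Lambda\varrho\}.
\]
\end{Lem}

\begin{proof}
Write each generator as a constant plus a letter whose symbol vanishes at $\alpha$. Then $w-\sigma(\alpha)$ is a combination of nonempty words in these letters, with coefficients $O(\Lambda)$. Lemma~\ref{words} and Schur's test give $\|[(w-\sigma(\alpha))^j]\one_{B_\varrho(\alpha)}\|\leq C(C_\nu\Lambda\varrho/2)^j$ for $j\leq k$. Now expand $\phi$ at $\sigma(\alpha)$ and use Cauchy's inequalities.
\end{proof}

\subsection{Levels}

We measure exponential sizes by a second small parameter. A \emph{level} is a number $g$ with $h^{9/10}\leq g<1$. All statements are for sufficiently small $g$, and they are uniform in $h$ and in the base points that occur.

\begin{Def}[Sizes of Operators]
For an operator $A$ on forms with coefficients in $L^2(U)$, we write $A\preceq t$ if $\|A\|\leq e^{t/h}$. We call $A$ \emph{moderate} if $A\preceq Cg$ for some $C$. We call it \emph{negligible} if, for every $C$, we have $A\preceq-Cg$ once $g$ is small enough. We write $A\approx A'$ if $A-A'$ is negligible. Such a relation holds \emph{on $E$} if it holds after multiplication on the right by $\one_E$.

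We say that $A$ is \emph{supported in $E$} if $A=\one_EA\one_E$. It has \emph{radius} $r$ if $\one_{E'}A\one_E=0$ whenever $\dist(E,E')>r$. It has \emph{approximate radius} $r$ if it differs from such an operator by a negligible one.
\end{Def}

The product of a moderate and a negligible operator is negligible. Also
\begin{equation}\label{poly}
h^{-C}\leq e^{g^{21/20}/h}.
\end{equation}
So summing polynomially many terms, or covering a set by polynomially many balls, adds at most $g^{21/20}$ to an exponent.

A differential operator is \emph{admissible} if it is a combination of words of length at most $g^{3/4}/h$, with constant matrix coefficients whose norms add up to at most $e^{g^{3/4}/h}$. For admissible $w,w'$, Lemma~\ref{words} gives the following facts, which we use freely.
\begin{itemize}
\item $[w]\preceq Cg^{3/4}$.
\item Truncating the kernel of $[w]$ to $|\alpha-\beta|\leq g^{1/3}$ causes an error $\preceq-cg^{2/3}$.
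\item $[w][w']-[ww']\preceq-cg^{2/3}$ after multiplication, on either side, by the characteristic function of $U_{-g^{1/3}}$.
\end{itemize}
These errors stay negligible when multiplied by boundedly many admissible $[w]$. In particular, away from $\partial U$ we have $D^2\approx0$, $J[w]\approx[w]\approx[w]J$, and $D[w]\approx[w]D$ if $w$ commutes with $\LL$.

\begin{Lem}\label{elliptic}
There is $C_0$ with the following property. Suppose that $r\geq g^{1/4}$, $B_{3r}(\alpha_0)\subset U$ and $|\ell_j(\alpha_0)|\geq C_0r$ for some $j$. Then there is an admissible $w$, lowering degrees by one, such that $H=[w]$ satisfies $\|H\one_{B_{2r}(\alpha_0)}\|\leq h^{-C}$ and $DH+HD\approx J$ on $B_r(\alpha_0)$.
\end{Lem}

\begin{proof}
Let $\iota_j$ be the adjoint of $\dd t_j\wedge$. Put $v=1+ihL_j/\ell_j(\alpha_0)$, $k=\lceil g^{9/10}/h\rceil$ and $w=\ell_j(\alpha_0)^{-1}\iota_j\sum_{l<k}v^l$. Then $-ih(\LL w+w\LL)=1-v^k$. If $C_0$ is large, Lemma~\ref{funct} with $\varrho=g^{1/3}$ gives $\|[v^l]\one_{B_{2r}(\alpha_0)}\|\leq h^{-C}2^{-l}$ for $l\le k$.
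\end{proof}

\section{Microlocal decomposition of the complex}\label{decomp}

A \emph{chain operator} is a moderate, degree preserving operator $A$ with $DA\approx AD$ and $JA\approx A\approx AJ$. Ordinary cutoff functions are not chain operators. We shall build substitutes for them out of polynomials in $Z$ and $M$.

\begin{Def}[Microlocal Decomposition]
Let $X$ be compact, $\partial U\subset X\subset\overline U$, and let $0<a\leq1/30$. A \emph{decomposition off $X$ with exponent $a$} consists, at each small level, of at most $g^{-C}$ chain operators $P_i\preceq g^{1+a}$ such that
\[
\textstyle\sum_iP_i\approx J\quad\text{on }U\setminus X_{g^a}.
\]
Each $P_i$ must be supported in a subset of $U_{-g^{1/3}}$ of diameter less than $g^a$, which we call its support.
\end{Def}

\begin{Pro}\label{partition}
There is a decomposition off $\partial U$.
\end{Pro}

\begin{proof}
The empty family is a decomposition off $\overline U$. Let $X'\subset X$ be consecutive sets of Lemma~\ref{strat}, let $S=X\setminus X'$, and let $(P_i)$ be a decomposition off $X$ with exponent $a$. We construct one off $X'$. Put
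\[
\tau=g^{a/2},\qquad r=g^{a/8},\qquad\delta=g^b.
\]
Here $b>0$ is small compared with $a/C$, where $C$ comes from Lemma~\ref{loj} with $\nu=2$.

\smallskip
\noindent{\bf Step 1: Bump operators.} We claim that for each $\alpha_0\in S\setminus X'_\delta$ there is a chain operator $\Psi\preceq g^{1+2b}$, of approximate radius $2g^a$ and supported in $B_r(\alpha_0)$, such that
\begin{equation}\label{bump}
\Psi\approx J\quad\text{on }B_{r/4}(\alpha_0)\cap X_\tau.
\end{equation}
It is enough to obtain the support condition up to a negligible error, since we can then truncate.

In case (E), take $H$ from Lemma~\ref{elliptic}, put $H'=H\one_{B_{r/2}(\alpha_0)}J$, and let $\Psi=DH'+H'D$. This is a chain operator because $D^2\approx0$, and it satisfies \eqref{bump}.

In cases (N) and (T), we cut off first across $S$ and then along $S$. Let $\Theta$ be $J$ minus the sum of those $P_i$ whose supports miss $X_\tau$. Then $\Theta\preceq3g^{1+a}$, and $\Theta$ has approximate radius $g^a$. It equals $J$ on $X_\tau$, it is negligible on $U\setminus X_{2\tau}$, and it satisfies the chain relations away from $\partial U$.

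Next let $k=\lceil g^{1-b}/h\rceil$ and
\[
\phi(z)=\sum_{j\leq k/4}\binom kjz^j(1-z)^{k-j}.
\]
If $|z-x|\leq\epsilon$ with $x\in[0,1]$, then $|\phi(z)|\leq(|z|+|1-z|)^k\leq e^{2\epsilon k}$. For small $\epsilon$, the usual tail bound for the binomial distribution also gives $|1-\phi(z)|\leq e^{-ck}$ if $x\leq1/9$, and $|\phi(z)|\leq e^{-ck}$ if $x\geq4/9$.

Take $p$ from Lemma~\ref{loj}. The operator $\phi(\hat p/r^2)$ is admissible and commutes with $\LL$. Put $\Phi=[\phi(\hat p/r^2)]$ and $E'=X_{4\tau}\cap B_{0.9r}(\alpha_0)$. Each $\alpha\in E'$ is within $4\tau$ of $S$, so
\[
r^{-2}\big|p(\kappa(\alpha))-|\alpha-\alpha_0|^2\big|\leq C\Lambda(r+\tau r^{-2})\leq C\Lambda g^{a/8}.
\]
Apply Lemma~\ref{funct} with $\varrho=g^{1/3}$, using the bounds on $\phi$ with $\epsilon=C\Lambda g^{a/8}$. For small $b$ we obtain
\begin{equation}\label{Phi}
\Phi\preceq g^{1+3b}\text{ on }E',\qquad\Phi\approx J\text{ on }E'\cap B_{r/3}(\alpha_0),\qquad\Phi\approx0\text{ on }E'\setminus B_{2r/3}(\alpha_0).
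\end{equation}
Define $\Psi=\Phi\one_E\Theta$, where $E=X_{3\tau}\cap B_{5r/6}(\alpha_0)$. Its size, radius and support are as claimed, and \eqref{bump} follows from \eqref{Phi}.

It remains to check the chain relations. We have $D\Psi-\Psi D\approx\Phi(D\one_E-\one_ED)\Theta$. After truncating the kernel of $D$, the commutator is supported within $g^{1/3}$ of $\partial E$, where $\Phi$ is moderate. Near the spherical part of $\partial E$ the factor $\Phi$ is negligible, by \eqref{Phi}. Near the rest of $\partial E$ the values of $\Theta$ are negligible. Hence $D\Psi\approx\Psi D$. The same argument gives $J\Psi\approx\Psi J$, and $\Psi J\approx\Psi$ because $\one_E\Theta J\approx\one_E\Theta$.

\smallskip
\noindent{\bf Step 2: Adding the bumps to the decomposition.} Choose a maximal $r/8$-separated set of points $\alpha_i$ in $S\setminus X'_\delta$, with bumps $\Psi_i$. Divide the points into $j_0$ classes so that the balls $B_r(\alpha_i)$ in each class are disjoint. The number $j_0$ depends only on $N$. Let $\Psi^{(j)}$ be the sum of the bumps of class $j$, and put
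\[
\Pi_0=J-\textstyle\sum_iP_i,\qquad\Pi_j=(J-\Psi^{(j)})\Pi_{j-1}.
\]
For each $\alpha_i$ of class $j$, add to the family the operator $\Psi_i\Pi_{j-1}$. It is a chain operator $\preceq Cg^{1+2b}$, and after a negligible change it is supported in $B_{2r}(\alpha_i)$. By telescoping, the sum of the enlarged family is $\approx J-\Pi_{j_0}$ on $U_{-\delta}$.

Let $\alpha\in U\setminus X'_{2\delta}$. We show that $\Pi_{j_0}\approx0$ on $B_{g^a}(\alpha)$. If $\dist(\alpha,X)\geq2g^a$, this is already true of $\Pi_0$. Otherwise $\alpha$ is within $r/8+2g^a$ of some $\alpha_i$, say of class $j$. The operator $\Pi_{j-1}$ has approximate radius $Cg^a$, which is much smaller than $\tau$ and $r$. So \eqref{bump} gives $\Pi_j\approx0$ on $B_{g^a}(\alpha)$.

Thus the enlarged family is a decomposition off $X'$ with exponent $b/2$.
\end{proof}

From now on $(P_i)$ and $a$ denote a fixed decomposition off $\partial U$ and its exponent.

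\section{Homotopy formulas}\label{homotopy}

\begin{Def}[$\theta$-Exactness]
A degree preserving operator $A$ is \emph{$\theta$-exact on $E$} at level $g$ if there is an operator $H\preceq\theta g$, lowering degrees by one, such that
\[
A-DH-HD\preceq-(1-\theta)g\quad\text{on }E,\text{ in degree }q.
\]
\end{Def}

Our aim is to show that $J$ is $\theta$-exact with $\theta$ small.

\subsection{Localization and amplification}

\begin{Lem}\label{localize}
Let $A=[w]$, with $w$ scalar and admissible and $\|A\|\leq C$. Let $0<\theta\leq1$ and $E\subset U_{-10g^a}$. If $A$ is $\theta$-exact on $B_{g^a}(\alpha)$ for every $\alpha\in E$, then it is $(\theta+Cg^a)$-exact on $E$. The operator $H$ can be taken of radius $4g^a$ and supported in $E_{4g^a}$.
\end{Lem}

\begin{proof}
Consider the $P_i$ whose supports meet $E$, and choose a point $\alpha_i\in E$ in each of these supports. Let $H_i$ be given by the hypothesis at $\alpha_i$, and put $R_i=A-DH_i-H_iD$. Let $\tilde P_i$ be the sum of all the $P_l$ whose supports meet $B_{2g^a}(\alpha_i)$. Then $\tilde P_i\approx J$ on that ball, so $\tilde P_iAP_i\approx AP_i$. For $H=\sum\tilde P_iH_iP_i$ we get
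\[
DH+HD\approx\sum\tilde P_i(A-R_i)P_i\approx A-\sum\tilde P_iR_iP_i\quad\text{on }E.
\]
The bounds follow from $P_i\preceq g^{1+a}$ and \eqref{poly}.
\end{proof}

The radius of $H$ in this lemma does not depend on the radii of the $H_i$. This is what allows us to square a homotopy formula any number of times.

\begin{Lem}\label{amplify}
Let $Q$ be a polynomial on $\C^{2m}$ of degree at most $\nu$, with coefficients bounded by $1$, such that $\|[\hat Q^k]\|\leq C$ whenever $\nu kh\leq1$. Let $g_0$ and $g=2^jg_0$ be levels, and let $k_0h\leq g_0$ and $\theta\leq1/2$. If $[\hat Q^{k_0}]$ is $\theta$-exact on $E\subset U$ at level $g_0$, then $[\hat Q^{2^jk_0}]$ is $(\theta+Cg^a)$-exact on $E_{-Cg^a}$ at level $g$. The constant $C$ does not depend on $j$.
\end{Lem}

\begin{proof}
Put $A=[\hat Q^{k_0}]$. Take $H$ from Lemma~\ref{localize} on $E_{-10g_0^a}$, and let $R=A-DH-HD$. In all degrees, $R\preceq(\theta+Cg_0^a)g_0$ and $R$ has approximate radius $5g_0^a$. Also $DR\approx RD$ away from $\partial U$. Writing $A^2=A(DH+HD)+(DH+HD+R)R$, we find
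\[
[\hat Q^{2k_0}]\approx A^2\approx D(AH+HR)+(AH+HR)D+R^2\quad\text{on }E_{-15g_0^a}.
\]
Here $AH+HR\preceq2(\theta+Cg_0^a)g_0$. In degree $q$ we have $R^2\preceq-2(1-\theta-Cg_0^a)g_0$ on the same set. Thus one doubling of the level increases $\theta$ by $Cg_0^a$ and shrinks the set by $15g_0^a$. Iterate, using $\sum_{i<j}(2^ig_0)^a\leq Cg^a$.
\end{proof}

Taking $Q=1$, we can amplify homotopies for $J$ itself. At nondegenerate points the starting homotopy comes from the classical Levi form estimate. We need it with polynomial control of the constants, and we prove it in Appendix~\ref{applevi}.

\begin{Lem}\label{levi}
Let $\epsilon>0$ be small and $h\leq\epsilon^{16}$. Let $\alpha_0\in(\Sigma\setminus\Sigma_q)\cap U_{-\epsilon}$, and suppose that all Levi eigenvalues at $\alpha_0$ have modulus at least $\epsilon$. Then there is $H$ with $\|H\|\leq h^{-C}$ such that, at level $h^{9/10}$, we have $DH+HD\approx J$ in degree $q$ on $B_{\epsilon^2/4}(\alpha_0)$.
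\end{Lem}

\subsection{Removing the degenerate points}

\begin{Pro}\label{main}
Let $X$ be any of the sets of Lemma~\ref{strat}; in particular $X$ may be $\partial U$. For every $\theta>0$ there is $b\in(0,a)$ such that $J$ is $\theta$-exact on $U\setminus X_{g^b}$ whenever $g$ is small and $h\leq g^{1/b}$.
\end{Pro}

\begin{proof}
There is nothing to prove for $X=\overline U$. Assume the assertion for $X$. We prove it for the preceding set $X'$, and we write $S=X\setminus X'$. Fix a small $\theta$, let $b$ be given by the assertion for $X$, and put
\[
r=g^{b/2},\qquad\delta=g^{b'}.
\]
The exponent $b'>0$ will be chosen last, as small as needed, and we assume $h\leq g^{2/b'}$.

It suffices to show that $J$ is $6\theta$-exact on $B_r(\alpha_0)$ for every $\alpha_0\in S\setminus X'_\delta$. Indeed, for $\alpha\in U\setminus X'_{2\delta}$ the ball $B_{g^a}(\alpha)$ lies either in $U\setminus X_{g^b}$ or in one of these balls. Lemma~\ref{localize} then gives the assertion for $X'$, with $7\theta$ and $b'/2$ in place of $\theta$ and $b$.

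In case (E) we apply Lemmas~\ref{loj} and~\ref{elliptic}. In case (N) we have $\alpha_0\notin\Sigma_q$, and Lemma~\ref{levi} applies with $\epsilon=\delta^C$. Hence $J$ is $\theta$-exact on $B_{2r}(\alpha_0)$ at the level $2^{-j}g$ that lies in $[h^{9/10},2h^{9/10})$. We conclude by Lemma~\ref{amplify} with $Q=1$. It remains to treat case (T), which we do in three steps.

\smallskip
\noindent{\bf Step 1: A polynomial that almost vanishes on $S$.} Put $\rho=g^{6/\theta}$. Choose $\nu$ with $(\nu+1)b/2\geq1+6/\theta$; this choice does not involve $b'$. Take $Q_0$ and $\Lambda=\delta^{-C}$ from Lemma~\ref{loj}, and let $Q=c_0Q_0/\Lambda$ with $c_0>0$ a small constant. Then $Q\circ\kappa$ is $1$-Lipschitz near $\alpha_0$, and $\|[\hat Q^k]\|\leq C$ for $\nu kh\leq1$ by Lemma~\ref{words}. On $S\cap B_{3r}(\alpha_0)$ we have $|Q\circ\kappa|\leq(3r)^{\nu+1}\leq\rho/4$. Since $X'$ does not meet this ball,
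\begin{equation}\label{Qsmall}
|Q\circ\kappa|\leq\rho/2\quad\text{on }X_{\rho/4}\cap B_{2r}(\alpha_0).
\end{equation}

If the distinguished coordinate of $Q_0$ corresponds to $Z_l$, let $W=-ic_0hM_l$. If it corresponds to $-ihM_l$, let $W=c_0Z_l$. In both cases $W$ commutes with $\LL$, and $\|[W^k]\|\leq C2^{-k}$ for $kh\leq1$. By \eqref{weyl},
\begin{equation}\label{ccr}
W\hat Q-\hat QW=\pm ihc_0^2/\Lambda.
\end{equation}

\smallskip
\noindent{\bf Step 2: A high power of $\hat Q$ is exact.} Choose $g_0=2^{-j}g$ in $[\rho^{2/b}/2,\rho^{2/b}]$. For small $b'$ we have $h\leq g_0^{1/b}$, so the assertion for $X$ applies at level $g_0$. It gives $J=DH+HD+R$ with $H\preceq\theta g_0$ and $R\preceq2\theta g_0$, and
\[
R\preceq-(1-\theta)g_0\quad\text{on }U\setminus X_{\rho^2},\text{ in degree }q.
\]
Let $k_0=\lceil g_0/(h\log(1/\rho))\rceil$ and $A=[\hat Q^{k_0}]$. At level $g_0$,
\[
A\approx JA\approx D(HA)+(HA)D+RA\quad\text{on }B_{2r}(\alpha_0).
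\]

We estimate $RA$ on two parts of this ball. On the part inside $X_{\rho/4}$, Lemma~\ref{funct} with $\varrho=g_0^{1/3}$ and \eqref{Qsmall} show that $A$ has norm at most $h^{-C}\rho^{k_0}\leq h^{-C}e^{-g_0/h}$. On the remaining part, the values of $A$ are negligible on $X_{\rho^2}$, because $A$ has approximate radius $g_0^{1/3}\leq\rho^2$. There we use the bound for $R$ in degree $q$. In both cases $RA\preceq-(1-\frac52\theta)g_0$ in degree $q$. So $A$ is $3\theta$-exact on $B_{2r}(\alpha_0)$ at level $g_0$.

Put $k=2^jk_0$. By Lemmas~\ref{amplify} and~\ref{localize}, $[\hat Q^k]$ is $4\theta$-exact on $B_{3r/2}(\alpha_0)$ at level $g$. We write
\begin{equation}\label{Qk}
[\hat Q^k]=DH'+H'D+R',
\end{equation}
with $H'$ supported in $B_{2r}(\alpha_0)$. By the choice of $k_0$,
\begin{equation}\label{ksize}
\frac{\theta g}{6\log(1/g)}\leq kh\leq\frac{\theta g}{3\log(1/g)}.
\end{equation}

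\smallskip
\noindent{\bf Step 3: From $\hat Q^k$ to the identity.} Commute $\hat Q^k$ with $W$ a total of $k$ times. By \eqref{ccr}, the result is a scalar:
\[
\sum_{l=0}^k(-1)^l\binom klW^{k-l}\hat Q^kW^l=k!\,(\pm ihc_0^2/\Lambda)^k=:\gamma.
\]
For small $b'$, \eqref{ksize} gives
\[
|\gamma|\geq\Big(\frac{khc_0^2}{e\Lambda}\Big)^k\geq g^{3k}\geq e^{-\theta g/h}.
\]
For any operator $Y$ put
\[
\mathcal A(Y)=\gamma^{-1}\sum_{l=0}^k(-1)^l\binom kl[W^{k-l}]\,Y\,[W^l].
\]
Then $\|\mathcal A(Y)\|\leq Ce^{\theta g/h}\|Y\|$. The operators $[W^l]$ commute with $D$, away from $\partial U$ and up to negligible errors. So \eqref{Qk} yields
\[
J\approx\mathcal A([\hat Q^k])\approx D\mathcal A(H')+\mathcal A(H')D+\mathcal A(R')\quad\text{on }B_r(\alpha_0).
\]
The $[W^l]$ have approximate radius $g^{1/3}$, so only the restriction of $R'$ to $B_{3r/2}(\alpha_0)$ matters in the last term. Hence $J$ is $6\theta$-exact on $B_r(\alpha_0)$.
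\end{proof}

\section{Proof of Theorem~\ref{micro}}\label{proofmain}

\subsection{Solving at one frequency}

A homotopy at a fixed level loses a factor $e^{\theta g/h}$, which is too much even for hyperfunctions. We avoid this loss by applying the homotopies in increasing order of level. Let $b$ be given by Proposition~\ref{main} for $X=\partial U$ and $\theta=1/20$.

\begin{Lem}\label{solve}
Let $V\subset\subset V'\subset\subset U$ be open. For every small $g_*>0$, and for $h$ small depending on $g_*$, there is an operator $\mathcal S_h\preceq g_*$ from $q$-forms to $(q-1)$-forms with the following properties. It has radius $Cg_*^a$ and is supported in a fixed compact subset of $U$. If
\[
\|F\|\leq1,\qquad\|\one_{V'}DF\|+\|\one_{V'}(1-J)F\|\leq e^{-2g_*/h},
\]
then $\|\mathcal S_hF\|\leq\exp(h^{b-1})$ and $\|\one_V(F-D\mathcal S_hF)\|\leq e^{-g_*/4h}$.
\end{Lem}

\begin{proof}
Let $g_l=2^lh^b$ for $0\leq l\leq l_*$, where $g_*/2<g_{l_*}\leq g_*$. Proposition~\ref{main} and Lemma~\ref{localize} give operators $H_l\preceq g_l/10$, of radius $4g_l^a$, such that $R_l=J-DH_l-H_lD\preceq-9g_l/10$ on $V'$ in degree $q$. Put $V^0=V'$ and $V^{l+1}=(V^l)_{-10g_l^a}$. These sets contain $V$ if $g_*$ is small. Let $D_l$ be $D$ truncated to radius $g_l^{1/3}$, and define
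\[
v_0=0,\qquad v_{l+1}=v_l+H_l\one_{V^l}(F-D_lv_l),\qquad\mathcal S_hF=v_{l_*+1}.
\]
The radius of $\mathcal S_h$ is at most $\sum5g_l^a\leq Cg_*^a$. Its norm is at most $\prod_lCe^{g_l/10h}\leq e^{g_*/h}$.

Put $F_l=F-Dv_l$. Apply the identity $1-DH_l=(1-J)+H_lD+R_l$ to $\one_{V^l}F_l$, and restrict the result to $V^{l+1}$. In the first two terms on the right, the cutoff $\one_{V^l}$ can be dropped with a negligible error. The operators $(1-J)D$, $D^2$ and $D-D_l$ are negligible on the support of $v_l$. Therefore
\[
\|\one_{V^{l+1}}F_{l+1}\|\leq e^{-9g_l/10h}\|\one_{V^l}F_l\|+e^{-g_*/h}+e^{-2g_l/h}(1+\|v_l\|).
\]
By induction, for $1\leq l\leq l_*+1$,
\[
\|\one_{V^l}F_l\|\leq e^{-g_{l-1}/2h},\qquad\|v_l\|\leq e^{g_0/10h}+l.
\]
For the second bound, note that the loss $g_l/10$ is smaller than the previous gain $g_{l-1}/2$. So every increment after the first has norm at most $1$. Taking $l=l_*+1$ proves the lemma.
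\end{proof}

\subsection{Return to hyperfunctions}

Represent the germ $f$ by a form whose coefficients are analytic functionals carried by $\overline{\omega'}$. In the Gevrey case, take a compactly supported $G^s$ representative in $\omega'$. We call a quantity \emph{small} if it is $O(e^{-c/h})$ for some $c>0$.

We use three standard properties of the FBI transform (see \cite{Bony,Sj,HR}). First, $T_hf=O(e^{\epsilon/h})$ on $U$ for every $\epsilon>0$. Second, a covector lies outside $WF_{C^\omega}(f)$ if and only if $T_hf$ is small in a neighborhood of it. Third, if $f$ is $G^s$ in $\omega'$, then $T_hf=O(\exp(-ch^{-1/s}))$ on $U$.

\smallskip
\noindent{\bf Step 1: Transforming the equation.} Suppose that $\varphi_h$ is holomorphic and $O(e^{C/h})$ on a fixed complex neighborhood of $\omega$, and is small in $L^2(\omega)$. By the two-constants theorem it is small on a complex neighborhood of $\overline{\omega'}$, so $f(\varphi_h)$ is small.

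Let $w$ be $1$ or $-ihL_j$, and let $\alpha$ lie in a compact subset of $U$. By \eqref{tail} below, the preceding remark applies to the conjugate of $w^*e_\alpha-T_h^*\one_UT_h(\one_\omega w^*e_\alpha)$. Hence, up to small errors on compact subsets of $U$,
\begin{equation}\label{transfer}
T_hf=JT_hf,\qquad T_h(-ih\LL f)=DT_hf.
\end{equation}

To compare different values of $h$, we write $e^h_\alpha$ for $e_\alpha$. A Gaussian integral gives
\begin{equation}\label{gauss}
|\langle e^h_{(y,\eta)},e^{h'}_{(y',\eta')}\rangle|\leq\exp\Big(-\frac{|y-y'|^2+hh'\,|\eta/h-\eta'/h'|^2}{2(h+h')}\Big).
\end{equation}
The same argument therefore proves the following rescaling property. Suppose that $T_hf$ is small on a bounded open set $V$, for $h$ in some sequence. Then $T_{h'}f(y,\eta)$ is small when $1/2\leq h'/h\leq2$ and $(y,\eta h/h')$ stays in a compact subset of $V$.

\smallskip
\noindent{\bf Step 2: The even dyadic frequencies.} Put $h_j=2^{-j}$. By \eqref{transfer} and the hypothesis on $\LL f$, both $DT_hf$ and $(1-J)T_hf$ are $O(e^{-c/h})$ on a neighborhood $V'\subset\subset U$ of $K^*$. Choose $V\supset K^*$ and a small $g_*<c/8$. Apply Lemma~\ref{solve} to $T_hf/(\|T_hf\|_{L^2(U)}+e^{-c/2h})$. For large $j$ we obtain $v^j=\mathcal S_{h_j}T_{h_j}f$ such that $T_{h_j}f-Dv^j$ is small in $L^2(V)$ and
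\begin{equation}\label{vj}
\|v^j\|\leq\exp(h_j^{b-1})\big(\|T_{h_j}f\|_{L^2(U)}+e^{-c/2h_j}\big).
\end{equation}
In particular $\|v^j\|=O(e^{\epsilon/h_j})$ for every $\epsilon>0$. Define
\[
u^{(1)}=\sum_{j\text{ large and even}}(-ih_j)\,\one_{\omega'}T_{h_j}^*v^j.
\]

For $\beta\in U$, a contour shift bounds $\int_{\omega'}e_\beta\varphi\,\dd x$ by a small quantity times the supremum of $|\varphi|$ on any given complex neighborhood of $\overline{\omega'}$. So the series converges to an analytic functional carried by $\overline{\omega'}$.

The frequency shells $\{0.6<h_j|\xi|<1.7\}$, for $j$ even, are separated by a fixed ratio. By \eqref{gauss}, and because the Gaussians are small outside $\omega'$, the form $T_{h_j}u^{(1)}+ih_jJv^j$ is small on $U$ for even $j$. Put $f^{(1)}=f-\LL u^{(1)}$. Applying \eqref{transfer} to $u^{(1)}$, we see that $T_{h_j}f^{(1)}$ is small near $K^*$ for even $j$.

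\smallskip
\noindent{\bf Step 3: The odd dyadic frequencies.} We have $\LL f^{(1)}=\LL f$, so we can repeat Step 2 for $f^{(1)}$ and odd $j$. This gives forms $v^j$, for $j$ odd, and their sum $u^{(2)}$. Then $T_{h_j}(f^{(1)}-\LL u^{(2)})$ is small near $K^*$ for odd $j$. We must check that the even frequencies are not spoiled.

Let $K^{**}$ be the union of the two dilates of $K^*$ by the factors $2$ and $1/2$ in $\xi$. By the rescaling property, for odd $j$ we have $T_{h_j}f^{(1)}=O(e^{-c_1/h_j})$ on a fixed neighborhood of $K^{**}$. In the second round choose $g_*<c_1/2$, and so small that $Cg_*^a$ is less than half the width of this neighborhood. The norm and radius bounds for $\mathcal S_h$ then show that $v^j$ is small near $K^{**}$ for odd $j$. By \eqref{gauss}, $T_{h_j}u^{(2)}$ is small near $K^*$ for even $j$. So is $T_{h_j}\LL u^{(2)}$, by \eqref{transfer} and Lemma~\ref{words}.

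Let $u=u^{(1)}+u^{(2)}$. Then $T_{h_j}(f-\LL u)$ is small near $K^*$ for all $j$. Every small $h$ is within a factor $\sqrt2$ of some $h_j$. By the rescaling property, $T_h(f-\LL u)$ is small near $K\cap\{|\xi|=1\}$. Hence $WF_{C^\omega}(f-\LL u)\cap K=\emptyset$.

\smallskip
\noindent{\bf Step 4: Gevrey regularity.} Put $s_0=1/(1-b)$, and let $f\in G^s$ with $1<s<s_0$. Then \eqref{vj} gives $\|v^j\|\leq C\exp(-ch_j^{-1/s})$ for even $j$. By Cauchy's inequalities, the derivatives of order $k$ of $T_h^*v$ are bounded by $C^{k+1}h^{-C}\max(k,1/h)^k\|v\|$. Summing over $j$, we find that $u^{(1)}$ is $G^s$ in $\omega'$. The same is then true of $f^{(1)}$, and hence of $u^{(2)}$. \qed

\section{Final comments}\label{final}

\subsection{The size of the class}

Write a generic real-analytic CR submanifold in normal coordinates as $\Im w=\varphi(z,\bar z,\Re w)$, with $\varphi(z,0,s)=\varphi(0,\bar z,s)=0$. Consider the complexification of $\kappa|_\Sigma$ near the characteristic covector $\lambda\cdot\dd\Re w$ over the origin. Its fiber through that covector is the zero set of the holomorphic map
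\[
\C^n\ni\chi\longmapsto\lambda\cdot\varphi_z(0,\chi,0)\in\C^n.
\]
If $\chi=0$ is an isolated zero, the complexified map is finite, so it is generically an immersion on every submanifold. The structure is then of finite ideal type near that covector. Nonfinite germs of maps $(\C^n,0)\to(\C^n,0)$ have infinite codimension, so the same is true of the hypersurface germs to which Theorem~\ref{local} does not apply. By Remark~\ref{CRcase}, the theorem also applies to every real-analytic pseudoconvex hypersurface without complex curves.

\subsection{The type condition cannot be omitted}

The product of the Heisenberg group in $\C^2$ with $\C$ has an everywhere degenerate Levi form, so $\Sigma_1=\emptyset$. Yet it inherits Lewy's obstruction in degree one.

Generic nondegeneracy alone is not enough for Theorem~\ref{micro} either. For $\Im w=|z_2|^2e^{-|z_1|^2}$, the Levi determinant is a negative multiple of $|z_2|^2$, so $\Sigma_0=\emptyset$. However, $\sqrt w$ is a CR function that is not real-analytic.

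\subsection{Smooth coefficients}

The identity in Step 3 of Proposition~\ref{main} costs a factor of about $(kh)^{-k}$, and it is useful only when $kh$ exceeds the thickness of the degenerate region. This is the source of the loss $\exp(h^{b-1})$ and of the restriction $s<s_0$. Our argument does not decide whether $\Sigma_q=\emptyset$ implies the Poincar\'e lemma for smooth forms or for distributions. It also does not cover involutive structures, necessarily not CR, that are of finite ideal type but not generically nondegenerate.

\appendix
\section{}

\subsection{Proof of Lemma~\ref{words}}\label{appwords}

Let $\beta=(y,\eta)$, and suppose that the symbols of the letters vanish at $\alpha_0$. Conjugation by $e^{i\eta\cdot x/h}$ turns a letter with symbol $\sigma$ into $\sigma(x,\eta)+hb-ih\sum a_j\partial_j$. Here $|\sigma(x,\eta)|\leq C(|\beta-\alpha_0|+|x-y|)$. Apply Cauchy's inequalities $k$ times on nested polydiscs around $x$, the largest of radius $c\sqrt{kh}$. Each $h\partial_j$ costs $C\sqrt{kh}$. For complex $x$ near $\overline\omega$ we get
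\begin{equation}\label{pointwise}
|we_\beta(x)|\leq h^{-N/4}C^{k+1}\big(|\beta-\alpha_0|+|x-y|+\sqrt{kh}\big)^ke^{(-\eta\cdot\Im x-|\Re x-y|^2/4+|\Im x|^2)/h}.
\end{equation}
Without the vanishing assumption, the same bound holds with the bracket replaced by $1$.

Let $\alpha=(y',\xi)$. Take $\chi\in C_c^\infty(\omega)$ with $0\leq\chi\leq1$ and $\chi=1$ on $\omega'$. In the integral defining $[w](\alpha,\beta)$, shift the contour to $x+i\epsilon\chi(x)(\eta-\xi)$, with $\epsilon$ a small constant. Since $U$ is bounded and lies over a compact subset of $\omega'$, the total exponent is at most $-c(|\alpha-\beta|^2+|x-y|^2)/h$. Part (1) follows, because $|x-y|^ke^{-c|x-y|^2/2h}\leq(C\sqrt{kh})^k$.

We claim next that
\begin{equation}\label{tail}
\|T_h(\one_\omega we_\beta)\|_{L^2(\R^{2N}\setminus U)}\leq C^kh^{-C}e^{-cr^2/h},\qquad\forall\beta\in U_{-r}.
\end{equation}
By \eqref{pointwise} we may replace $\one_\omega$ by a smooth cutoff equal to $1$ near $\operatorname{supp}\chi$. The same contour shift, normalized when $|\eta-\xi|>1$, then bounds the transform pointwise outside $U$ by the right side of \eqref{tail}. Integration by parts bounds it by $C^kh^{-C}(1+|\alpha|)^{-2N-1}$. Integrating the product of these two bounds gives \eqref{tail}.

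Finally, we may move letters from one factor to the other in an integral over $\omega$. By \eqref{pointwise}, the boundary terms are $O(C^kh^{-C}e^{-c/h})$. This proves the assertion about adjoints. It also shows that, up to such an error, the kernel of $[w_1][w_2]$ is
\[
(2\pi h)^{-N}\big\langle T_h(\one_\omega w_2e_\beta),T_h(\one_\omega w_1^*e_\alpha)\big\rangle_{L^2(U)}.
\]
By \eqref{tail}, applied to either factor, we may replace $U$ by $\R^{2N}$. Since $T_h$ is an isometry, one more integration by parts gives (2). \qed

\subsection{Proof of Lemma~\ref{levi}}\label{applevi}

Put $r=\epsilon^2$, $B=B_r(\alpha_0)$ and $\varpi=\sqrt h+|\ell|$. For a $q$-form $F$ let
\[
\mathcal E(F)=\|DF\|^2+\|D^*F\|^2+\|\varpi(1-J)F\|^2.
\]
We use the same letter for the associated sesquilinear form.

\smallskip
\noindent{\bf Step 1: The basic estimate.} We show that
\begin{equation}\label{coercive}
\epsilon\|\varpi F\|^2\leq C\mathcal E(F)\quad\text{if }F\text{ is supported in }B.
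\end{equation}
After a constant unitary change of the $t_j$, the Levi matrix at $\alpha_0$ is diagonal, with entries $\lambda_j$. Put $A_j=[-ihL_j]$. The anticommutation relations for $\dd t_j\wedge$ and $\iota_k$ give
\begin{equation}\label{bochner}
\|DF\|^2+\|D^*F\|^2=\sum_j\|A_jF\|^2+\sum_{j,k}\big\langle(A_jA_k^*-A_k^*A_j)\iota_kF,\iota_jF\big\rangle.
\end{equation}
The commutator of $-ihL_j$ with $(-ihL_k)^*$ is $h$ times a letter with symbol $\frac1i\{\ell_j,\bar\ell_k\}$. By Lemma~\ref{words}, $A_jA_k^*-A_k^*A_j=h\lambda_j\delta_{jk}J+O(hr)$ on $B$. In particular
\[
\|A_jF\|^2\geq-h\lambda_j\langle JF,F\rangle-Chr\|F\|^2.
\]
We use this for those $j$ with $\lambda_j<0$. Since $\alpha_0\notin\Sigma_q$, for every $|I|=q$ we have
\[
\sum_{\lambda_j<0}|\lambda_j|+\sum_{j\in I}\lambda_j=\sum_{j\notin I,\ \lambda_j<0}|\lambda_j|+\sum_{j\in I,\ \lambda_j>0}\lambda_j\geq\epsilon.
\]
As $J\geq0$, the right side of \eqref{bochner} is at least $\epsilon h\langle JF,F\rangle-Chr\|F\|^2$.

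Up to a negligible error, $\|F\|^2=\langle JF,F\rangle+\|(1-J)F\|^2$. Hence $\epsilon h\|F\|^2\leq2\mathcal E(F)$. By \eqref{bochner} again, $\sum\|A_jF\|^2\leq\mathcal E(F)+Ch\|F\|^2$. Finally $\|A_j-\ell_jJ\|\leq C\sqrt h$ by Lemma~\ref{words}. These three bounds give \eqref{coercive}.

\smallskip
\noindent{\bf Step 2: Decay of the Green operator.} We use the conjugation argument of Combes and Thomas \cite{CoTh}. For $F$ supported in $B_{r/4}(\alpha_0)$, let $v=GF\in L^2(B)$ be the solution of $\mathcal E(v,\cdot)=\langle F,\cdot\rangle$ on $L^2(B)$. Put $\psi=\epsilon^2h^{-1/2}\dist(\cdot,B_{r/4}(\alpha_0))$.

The kernels of $D$, $D^*$ and $\varpi J$ are bounded by $Ch^{-N}\varpi(\beta)e^{-c|\alpha-\beta|^2/h}$. By Schur's test, each of these operators is bounded by $C\|\varpi\,\cdot\|$, and conjugation by $e^{\pm\psi}$ changes it by at most $C\epsilon^2\|\varpi\,\cdot\|$. Therefore \eqref{coercive} gives
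\[
c\epsilon\|\varpi e^\psi v\|^2\leq\Re\mathcal E(v,e^{2\psi}v)\leq\|F\|\,\|e^\psi v\|.
\]
Thus $\|e^\psi G\|\leq h^{-C}$. Outside $B_{r/2}(\alpha_0)$ we have $\psi\geq h^{-1/4}/4$, so there the values of $G$ are negligible at level $h^{9/10}$. Consequently, on $B_{r/4}(\alpha_0)$,
\[
\big(DD^*+D^*D+(1-J)\varpi^2(1-J)\big)G\approx1.
\]
Multiplying on the left by $J$, we obtain $J\approx D(D^*G)+Y$, where $Y=D^*DG$.

\smallskip
\noindent{\bf Step 3: Factoring $Y$ through $D$.} The values of $Y$ are negligible outside $B$. Moreover $D^*Y\approx0$, $(1-J)Y\approx0$ and $DY\approx D$ on $B_{r/4}(\alpha_0)$. Applying \eqref{coercive} to $\one_BYF$ gives
\[
\|YF\|^2\leq\|h^{-C}DF\|^2+\|\eta F\|^2,
\]
with $\eta$ a negligible scalar. So the map $(h^{-C}DF,\eta F)\mapsto YF$ is a contraction on a subspace of a Hilbert space, and it extends to a contraction on the whole space. This yields $Y\approx H'D$ on $B_{r/4}(\alpha_0)$, with $\|H'\|\leq h^{-C}$. We take $H=D^*G\one_{B_{r/4}(\alpha_0)}$ in degree $q$, $H=H'$ in degree $q+1$, and $H=0$ in the other degrees. \qed

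\end{document}
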